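\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cL{\mathcal{L}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Non-local Bellman equations]{Schauder estimates for non-local Bellman equations with general L\'evy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35R09, 35B65, 35D40, 60J76}
\keywords{Non-local elliptic equations, Schauder estimates, Evans--Krylov theorem, singular L\'evy measures.}

\begin{abstract}
We prove Schauder and Dini estimates for an arbitrary infimum of L\'evy operators of order $\sigma\in(0,2)$. The L\'evy measures satisfy only integral bounds and may be non-symmetric, singular, or purely atomic. For $C^\alpha$ data, bounded viscosity solutions belong to the Lipschitz--Zygmund space $\Lambda^{\sigma+\alpha}$ whenever $\sigma+\alpha\le\max\{1,\sigma\}+\varepsilon$, and the estimates are uniform as $\sigma\to2$. For non-concave equations the estimate holds when $\sigma+\alpha<1$. The thresholds $\max\{1,\sigma\}$ and $1$ are optimal, even for smooth symmetric kernels in one dimension. In particular, solutions of non-local Bellman equations need not be $C^{1,1}$.
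\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns Schauder estimates for non-local elliptic equations which are nonlinear and are driven by singular jump measures. In the second-order case the picture is classical. A linear operator $L$ with constant coefficients satisfies $[D^2u]_{C^\alpha}\le N[Lu]_{C^\alpha}$ for $\alpha\in(0,1)$. By the Evans--Krylov theory, so does an infimum of such operators when $\alpha$ is small; see \cite{CC}. Nothing is required of the operators beyond uniform ellipticity.

We look for an equally general result for the non-local Bellman equation
\begin{equation}\label{bellman}
\inf_a\,(L_au-f_a)-\lambda u=0 .
\end{equation}
Here $\lambda\ge0$, the index set is arbitrary, and each $L_a$ is a L\'evy operator
\begin{equation}\label{levy}
Lu(x)=b_r\cdot\nabla u(x)+\int_{\bR^d}\big(u(x+y)-u(x)-y\cdot\nabla u(x)1_{B_r}(y)\big)\,\mu(dy),
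\end{equation}
where $\mu$ is a nonnegative measure on $\bR^d\setminus\{0\}$. The vector $b_r$ depends on the radius $r>0$ in such a way that $L$ does not. Given $\sigma\in(0,2)$ and $\nu,\Lambda>0$, we write $L\in\cL_\sigma$ if, for all $r>0$ and all unit vectors $e$,
\begin{gather}
\mu(B_r^c)\le(2-\sigma)\Lambda r^{-\sigma},\qquad |b_r|\le\Lambda r^{1-\sigma},\label{upper}\\
\int_{B_r}(e\cdot y)^2\,\mu(dy)\ge\nu r^{2-\sigma},\quad\text{with $(e\cdot y)_+^2$ in place of $(e\cdot y)^2$ if $\sigma<1$.}\label{lower}
\end{gather}
For symmetric operators these conditions say precisely that the symbol of $-L$ is comparable to $|\xi|^\sigma$; see \cite{FR1,FR2}. Examples are $-\sum_i(-\partial_{e_i}^2)^{\sigma/2}$ and the operator with the atomic measure $\sum_i\sum_{k\in\bZ}2^{k\sigma}(\delta_{2^{-k}e_i}+\delta_{-2^{-k}e_i})$, for any basis $\{e_i\}$. The version of \eqref{lower} with the positive part appears in \cite{IS}.

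Our starting point is the paper of Dong and Kim \cite{DK}. They treated a single operator whose measure has a possibly non-symmetric density satisfying
\begin{equation}\label{comparable}
(2-\sigma)\nu|y|^{-d-\sigma}\le K(y)\le(2-\sigma)\Lambda|y|^{-d-\sigma},
\end{equation}
with a cancellation condition when $\sigma=1$. For such operators they obtained Schauder and Dini estimates which are uniform in $\lambda$ and as $\sigma\to2$; see also Bass \cite{Ba}. Their operators belong to $\cL_\sigma$ after a change of $\nu$ and $\Lambda$. The theory has since grown in two directions. For \emph{linear} equations, \eqref{comparable} has been replaced by conditions that allow singular measures \cite{RS,Ku,HWW,FR1,LZ}. For \emph{Bellman} equations, the Evans--Krylov theorem of Caffarelli and Silvestre \cite{CS2} was followed by the Schauder estimates of Jin and Xiong \cite{JX} and Serra \cite{Se}, the Dini estimates of \cite{DZ,DJZ}, and the extension to state-dependent controls in \cite{CRT}.

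To our knowledge, the two directions have not been combined. The closest results, \cite{Se,DZ,DJZ}, assume \eqref{comparable} and rest on the non-local Krylov--Safonov theory which began with \cite{CS1}. That theory is not available for $\cL_\sigma$: Fern\'andez-Real and Ros-Oton \cite{FR1} pose as an open question whether linear equations with measurable dependence on $x$ have a H\"older estimate in this class. We do not answer that question, but show that the Schauder theory for \eqref{bellman} does not depend on it. We also find the optimal range of exponents.

We need some notation. We write $\|\cdot\|$ for the norm of $L_\infty(\bR^d)$, $C_b$ for the bounded continuous functions, and $C_b^\infty$ for the smooth functions which are bounded together with all derivatives. Put
\[
T_hu=u(\cdot+h),\qquad \delta_h^2u=T_hu+T_{-h}u-2u,\qquad [u]_{\Lambda^s}=\sup_{h\ne0}|h|^{-s}\|(T_h-1)^3u\|.
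\]
For $0<s<3$, $\|u\|+[u]_{\Lambda^s}$ is a norm on the Lipschitz--Zygmund space $\Lambda^s$, which is $C^s$ if $s$ is not an integer. Besides \eqref{bellman} we consider the Isaacs equation
\begin{equation}\label{isaacs}
\inf_a\sup_{a'}\,(L_{aa'}u-f_{aa'})-\lambda u=0 .
\end{equation}
We always assume that the operators lie in $\cL_\sigma$, that the left-hand side is finite for $u=0$, and that each of the functions $f=f_a$ or $f_{aa'}$ satisfies
\[
|f(x)-f(y)|\le\omega(|x-y|).
\]
Here $\omega$ is a continuous nondecreasing function on $[0,\infty)$, and $\omega(0)>0$ is allowed. For $\beta\ge\sigma$ we set
\[
\omega_\beta(r)=\sup_{t\ge1}t^{\sigma-\beta}\omega(tr).
\]
A function $u\in C_b$ is a (viscosity) subsolution in an open set $\Omega$ if the left-hand side of the equation, evaluated on $\varphi$ at $x$, is nonnegative whenever $\varphi\in C_b^\infty$ touches $u$ from above at $x\in\Omega$. Touching from above means that $\varphi\ge u$ in $\bR^d$ and $\varphi(x)=u(x)$. Supersolutions are defined symmetrically, and a \emph{solution} is both. Constants $N$ depend on $d,\sigma,\nu,\Lambda$ and on the exponents in the statement at hand, unless we say otherwise.

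Our main result is the following.

\begin{theorem}\label{thm1}
Let $0<\sigma<2$. There are constants $\varepsilon\in(0,\min\{1,\sigma\})$ and $N$, depending only on $d,\sigma,\nu,\Lambda$, such that with
\[
\beta=\max\{1,\sigma\}+\varepsilon
\]
every solution $u$ of \eqref{bellman} in $\bR^d$, for any $\lambda\ge0$, satisfies
\begin{equation}\label{main}
\lambda\|T_hu-u\|\le\omega(|h|),\qquad \|(T_h-1)^3u\|\le N|h|^\sigma\omega_\beta(|h|)\qquad\text{for all }h\ne0 .
\end{equation}
Moreover, there is $\sigma_1=\sigma_1(d,\nu,\Lambda)<2$ such that $\varepsilon$ and $N$ can be taken independent of $\sigma\in[\sigma_1,2)$.
\end{theorem}

For H\"older or Dini data this gives the next theorem. In it, $L$ is either $(-\Delta)^{\sigma/2}$ or any operator in $\cL_\sigma$, and $Lu$ is understood as a distribution.

\begin{theorem}[Schauder and Dini estimates]\label{thm2}
Let $\beta$ be as in Theorem \ref{thm1}, let $\bar\alpha=\beta-\sigma\in(0,1)$, and let $u$ be a solution of \eqref{bellman} in $\bR^d$.

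i) If $0<\alpha\le\bar\alpha$, then
\begin{equation}\label{schauder}
[u]_{\Lambda^{\sigma+\alpha}}+[Lu]_{C^\alpha}+\lambda[u]_{C^\alpha}\le N\sup_a[f_a]_{C^\alpha}.
\end{equation}

ii) If $\omega$ is bounded and $\int_0^1\omega(t)t^{-1}dt<\infty$, then for $r=|x-y|$,
\begin{equation}\label{dini}
|Lu(x)-Lu(y)|\le N\int_0^r\frac{\omega(t)}t\,dt+Nr^{\bar\alpha}\int_r^\infty\frac{\omega(t)}{t^{1+\bar\alpha}}\,dt .
\end{equation}

For data of either kind, $Lu$ is bounded and \eqref{bellman} holds at every point. The constants $N$ are independent of $\lambda$ and stay bounded as $\sigma\to2$.

iii) If $\lambda>0$, $\omega(0)=0$, and $\sup_a\|f_a\|<\infty$, then \eqref{bellman} has exactly one solution in $\bR^d$, and $\lambda\|u\|\le\sup_a\|f_a\|$.
\end{theorem}

For a single operator the restriction on $\alpha$ disappears, so Theorems 1.1 and 1.2 of \cite{DK} are recovered in full; see Remark \ref{linear}. Localization gives an Evans--Krylov theorem for $\cL_\sigma$.

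\begin{corollary}[Local estimate]\label{local}
Let $0<\alpha\le\bar\alpha$ and $\sigma+\alpha<2$. Fix a nonnegative $\chi\in C_0^\infty(B_{3/2})$ with $\chi=1$ on $B_1$. If $u\in C^\alpha(\bR^d)$ is a solution of \eqref{bellman} in $B_3$ with $\lambda=0$, then
\[
[\chi u]_{\Lambda^{\sigma+\alpha}}\le N\sup_a\|f_a\|_{C^\alpha(B_3)}+N\|u\|_{C^\alpha(\bR^d)} .
\]
\end{corollary}

The last norm cannot be replaced by $\|u\|$, even under \eqref{comparable}; see \cite{Se}. Below the Lipschitz threshold, concavity of the equation is not needed.

\begin{theorem}\label{thm3}
i) If $\alpha>0$, $\sigma+\alpha<1$, and $u$ is a solution of \eqref{isaacs} in $\bR^d$, then
\[
[u]_{C^{\sigma+\alpha}}+\lambda[u]_{C^\alpha}\le N\sup_{a,a'}[f_{aa'}]_{C^\alpha}.
\]

ii) If $0<\gamma<1$, $\gamma\le\sigma$, and $u$ is a solution of \eqref{isaacs} in $B_3$ with $\lambda=0$, then $[u]_{C^\gamma(B_1)}\le N(\|u\|+\omega(1))$.
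\end{theorem}

The last theorem shows that neither threshold can be raised. Call a family of operators \emph{regular} if they have the form $\frac12\int\delta_y^2u\,K(y)\,dy$ with even kernels satisfying $K(y)\ge c|y|^{-d-\sigma}$ and $|D^kK(y)|\le C_k|y|^{-d-\sigma-k}$ for all $k\ge0$, where $c>0$ and $C_k$ are common to the family.

\begin{theorem}[Optimality]\label{thm4}
Let $d\ge1$.

i) Let $\max\{1,\sigma\}<\beta<\min\{2,1+\sigma\}$. There are a regular family $\{L_a\}$, a bounded Lipschitz function $f$ vanishing near the origin, and a solution of $\inf_aL_au=f$ in $\bR^d$ which is not $C^{\beta'}$ near the origin for any $\beta'>\beta$.

ii) Let $1<\beta<\sigma$. There is an equation \eqref{isaacs} with a regular family, $\lambda=0$, and $\omega(r)=N\min\{r,1\}$, which has a solution in $\bR^d$ that is not $C^{\beta'}$ near the origin for any $\beta'>\beta$.
\end{theorem}

Thus, for $\alpha\in(0,1)$, the estimate \eqref{schauder} holds for all values of $\nu$ and $\Lambda$ if and only if $\sigma+\alpha\le1$. For every $\sigma$, the number $\varepsilon$ in Theorem \ref{thm1} must tend to zero as $\Lambda/\nu\to\infty$. Ros-Oton, Torres-Latorre, and Weidner \cite[Section 1.1]{RTW} asked whether solutions of $\inf_aL_au=0$ with smooth kernels have more regularity than $C^{\max\{1,\sigma\}+\varepsilon}$, and in particular whether they are $C^{1,1}$. Part i) answers this in the negative. Part ii) gives non-classical solutions of non-concave equations for every $\sigma>1$, already on the line. For counterexamples in the second-order case, see \cite{NV,Fe}.

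The proof of Theorem \ref{thm1} uses the blow-up scheme of Serra \cite{Se}, in which the equation is replaced by inequalities for differences of $u$. The new point is that, because $\sigma<2$, a quantitative strong maximum principle can take the place of the Krylov--Safonov theory. Together with the identity
\begin{equation}\label{identity}
\delta_{2h}^2u(x)=\delta_h^2u(x+h)+2\delta_h^2u(x)+\delta_h^2u(x-h),
\end{equation}
it forces every blow-up to be concave (Proposition \ref{concave}). Concave blow-ups are then excluded by a Liouville theorem (Proposition \ref{liouville}). Convexity of blow-ups plays a similar role in non-local obstacle problems \cite{CRS,RTW}, where it is obtained by other means.

\begin{remark}
The positive part in \eqref{lower} cannot be omitted from Theorem \ref{thm1} when $\sigma<1$; see Remark \ref{onesided}. We do not know whether it can be omitted in the smaller range $\sigma+\alpha<1$. We also leave open the endpoint $\sigma+\alpha=1$ for \eqref{isaacs}, and we do not treat measures depending on $x$.
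\end{remark}

Section \ref{sec2} collects auxiliary estimates. Theorems \ref{thm1} and \ref{thm3} are proved in Section \ref{sec3}, Theorem \ref{thm2} and Corollary \ref{local} in Section \ref{sec4}, and Theorem \ref{thm4} in Section \ref{sec5}.

\section{Auxiliary estimates}\label{sec2}

Integrating \eqref{upper}, for $0\le\tau<\sigma<\tau'$ we get
\begin{equation}\label{moments}
\begin{gathered}
\int_{B_r^c}|y|^\tau d\mu\le\frac{(2-\sigma)\sigma\Lambda}{\sigma-\tau}\,r^{\tau-\sigma},\\
\int_{\bR^d}\min\{r,|y|\}^{\tau'}d\mu\le\frac{(2-\sigma)\tau'\Lambda}{\tau'-\sigma}\,r^{\tau'-\sigma}.
\end{gathered}
\end{equation}
In particular, for $L\in\cL_\sigma$ and $r>0$,
\begin{equation}\label{Lbound}
\|L\varphi\|\le N(d,\Lambda)\,r^{-\sigma}\big(\|\varphi\|+r\|D\varphi\|+r^2\|D^2\varphi\|\big).
\end{equation}
If $\sigma>1$, we may let $r\to\infty$ in \eqref{levy}, so $L$ annihilates affine functions. The class $\cL_\sigma$ is scale invariant: the operator sending $u(r\,\cdot)$ to $r^\sigma(Lu)(r\,\cdot)$ is again in $\cL_\sigma$.

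Let $M^+=M_\sigma^+=\sup_{L\in\cL_\sigma}L$ and $M^-=\inf_{L\in\cL_\sigma}L$. A continuous function is \emph{admissible} if it is $O((1+|x|)^\tau)$ for some $\tau<\sigma$. For admissible $w$, the inequality $M^+w\ge g$ in $\Omega$ means that $M^+\varphi(x)\ge g(x)$ whenever an admissible $\varphi\in C^2$ touches $w$ from above at $x\in\Omega$. The inequality $M^-w\le g$ means $M^+(-w)\ge-g$. We say that $\varphi$ is $C^{1,1}$ at $x$ if $\varphi(x+y)=\varphi(x)+p\cdot y+O(|y|^2)$ for some vector $p$. In that case \eqref{levy} defines $L\varphi(x)$.

We fix $\Theta\in C_b^\infty$ with $\Theta(0)=0$, $\Theta>0$ elsewhere, and $\Theta=1$ outside $B_1$. We also fix smooth functions $\zeta_R$ with $1_{B_{2R}^c}\le\zeta_R\le1_{B_R^c}$. The first three lemmas adapt standard viscosity arguments (cf.\ \cite{CS1}) to $\cL_\sigma$.

\begin{lemma}\label{pointwise}
In the definition of $M^+w\ge g$ one may use any admissible test function which is $C^{1,1}$ at the contact point. The same holds for sub- and supersolutions of \eqref{isaacs}, with bounded test functions.
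\end{lemma}

\begin{proof}
Let such a function $\varphi$ touch from above at $0$, and let $q$ be a quadratic polynomial which lies above $\varphi$ near $0$ and agrees with it to first order. Take smooth $g_n$ with $\varphi\le g_n\le\varphi+C$ in $\bR^d$ and $g_n\le\varphi+n^{-2}$ in $B_n$. If $\varphi$ is bounded, we can take $g_n\in C_b^\infty$. For large $n$, the function $\varphi_n=(1-\zeta_{1/n})q+\zeta_{1/n}g_n$ satisfies $0\le\varphi_n-\varphi\le C\min\{1,|y|^2\}$, and $\varphi_n\to\varphi$ locally uniformly. By \eqref{moments}, $L\varphi_n(0)\to L\varphi(0)$ uniformly in $L\in\cL_\sigma$.
\end{proof}

\begin{lemma}\label{stability}
Let $0\le\tau<\sigma_*\le\sigma_k<2$. Suppose that $w_k\to w$ locally uniformly, that $|w_k|\le C(1+|x|)^\tau$, and that $M^+_{\sigma_k}w_k\ge g_k$ in a fixed neighborhood of $x_0$, on which $g_k$ converges uniformly to a continuous function $g$. If $\varphi\in C^2$ touches $w$ from above at $x_0$ and $|\varphi|\le C(1+|x|)^\tau$, then
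\[
\liminf_{k\to\infty}M^+_{\sigma_k}\varphi(x_0)\ge g(x_0).
\]
\end{lemma}

\begin{proof}
For small $\delta$ and large $R$ put $\tilde\varphi=\varphi+\delta\Theta(\cdot-x_0)+3C\zeta_R(1+|x|)^\tau$. For large $k$, the function $w_k-\tilde\varphi$ has a global maximum at a point $x_k$, and $x_k\to x_0$. Hence $M_{\sigma_k}^+\tilde\varphi(x_k)\ge g_k(x_k)$. By \eqref{moments}, the functions $L\tilde\varphi$ with $L\in\bigcup_k\cL_{\sigma_k}$ are equicontinuous at $x_0$, and $|L(\tilde\varphi-\varphi)(x_0)|\le C'(\delta+R^{\tau-\sigma_*})$. Let $k\to\infty$, and then $\delta\to0$ and $R\to\infty$.
\end{proof}

For a compactly supported probability measure $\rho$, put $u_\rho=\int T_hu\,\rho(dh)$.

\begin{lemma}\label{differences}
Let $u$ be a subsolution and $v$ a supersolution of \eqref{bellman} in $\Omega$, and let $\rho$ have finite support. Then $w=u_\rho-v$ satisfies
\[
M^+w\ge\lambda w-\int\omega(|h|)\,\rho(dh)\quad\text{in }\Omega_\rho=\{x\in\Omega:x+\supp\rho\subset\Omega\}.
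\]
If $\Omega=\bR^d$, then $\lambda w\le\int\omega(|h|)\,\rho(dh)$. For \eqref{isaacs} the same holds when $\rho$ is a point mass.
\end{lemma}

\begin{proof}
Let $u^\delta(x)=\max_z(u(x+z)-|z|^2/\delta)$ and $v_\delta(x)=\min_z(v(x+z)+|z|^2/\delta)$. The extrema are attained with $|z|\le C\sqrt\delta$. The functions $u^\delta$ and $-v_\delta$ are semiconvex and uniformly bounded, and they converge locally uniformly to $u$ and $-v$.

Suppose that an admissible $\varphi\in C^2$ touches $w^\delta=(u^\delta)_\rho-v_\delta$ from above at a point $x$ of a fixed compact subset of $\Omega_\rho$, with $\delta$ small. When a finite sum of semiconvex functions is touched from above by a $C^2$ function, each term is $C^{1,1}$ at the contact point. So $v_\delta$ and $T_hu^\delta$, $h\in\supp\rho$, are $C^{1,1}$ at $x$. Let $z'$ realize the minimum in $v_\delta(x)$, and put
\[
F(\phi)=\inf_a\sup_{a'}\big(L_{aa'}\phi(x)-f_{aa'}(x+z')\big).
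\]
The function $v_\delta(\cdot-z')-|z'|^2/\delta$ touches $v$ from below at $x+z'$. Lemma \ref{pointwise} therefore gives $F(v_\delta)\le\lambda v(x+z')\le\lambda v_\delta(x)$. In the same way,
\[
F(T_hu^\delta)\ge\lambda u^\delta(x+h)-\omega(|h|+2C\sqrt\delta).
\]
For \eqref{bellman}, $F$ is concave. Hence in both cases
\[
M^+\varphi(x)\ge M^+w^\delta(x)\ge F((u^\delta)_\rho)-F(v_\delta)\ge\lambda w^\delta(x)-\int\omega(|h|+2C\sqrt\delta)\,\rho(dh).
\]
The first assertion follows from Lemma \ref{stability}.

If $\Omega=\bR^d$, then for any $x_0$ and $R$ the function $w-2\|w\|\Theta((\cdot-x_0)/R)$ attains its maximum at a point where $w\ge w(x_0)$. By \eqref{Lbound},
$\lambda w(x_0)\le\int\omega\,d\rho+N\|w\|R^{-\sigma}$. Let $R\to\infty$.
\end{proof}

Consequently, a solution $u$ in $\bR^d$ satisfies
\begin{equation}\label{structure}
\lambda\|T_hu-u\|\le\omega(|h|),\qquad M^+(u_\rho-u)\ge-2\int\omega(|h|)\,\rho(dh)\quad\text{in }\bR^d
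\end{equation}
for all $\rho$ allowed in the lemma. This is all that we use of the equation in the proof of Theorem \ref{thm1}.

The next lemma is a quantitative strong maximum principle. It is proved with an exponential barrier of Hopf type.

\begin{lemma}\label{hopf}
For each $\eta\in(0,1)$ there is $c_\eta=c_\eta(\nu,\Lambda)\in(0,1)$ with the following property. If $z\ge0$ is admissible, $M^-z\le c_\eta$ in $B_5$, and $z\ge1$ in a ball $B_\eta(x_1)$ with $|x_1|\le2$, then $z(0)\ge c_\eta$.
\end{lemma}

\begin{proof}
Let $H(t)=e^t-1-t$. For $T\ge1$, let $I(T)$ be the infimum of $\int_{B_1}H(Te\cdot y)\,d\mu$ over $L\in\cL_\sigma$ and unit vectors $e$. If $\sigma<1$, then $I(T)\ge\nu T^2/2$, since $H(t)\ge t_+^2/2$. If $\sigma\ge1$, we use $H(t)\ge\min\{t^2,|t|\}/3$, which gives for $y\in B_1$
\[
H(Te\cdot y)\ge\frac T3(e\cdot y)^2\min\{T,|y|^{-1}\}\ge\frac T3(e\cdot y)^2\int_{1/T}^11_{B_s}(y)\,\frac{ds}{s^2}.
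\]
By \eqref{lower}, $I(T)\ge\frac\nu3T\log T$. In either case we can fix $T$ with $I(T)\ge\Lambda T+2\Lambda+2$.

Choose $r\in(0,\eta/2)$ with $e^T\Lambda Tr\le\eta$, and put $p=T/r$. Take $\varphi\in C^2$ with $0<\varphi\le1$ and $\varphi=e^{-p|x-x_1|}$ outside $B_{\eta/2}(x_1)$. Let $|x-x_1|\ge\eta$ and $n=(x_1-x)/|x_1-x|$. For $y\in B_r$ we have $|x+y-x_1|\le|x-x_1|-n\cdot y+|y|^2/(2\eta)$, and so
\[
\varphi(x+y)/\varphi(x)\ge e^{p\,n\cdot y}-e^Tp|y|^2/(2\eta).
\]
For $y\notin B_r$ we only use $\varphi(x+y)\ge0$. Since $\nabla\varphi(x)=p\varphi(x)n$, it follows from \eqref{levy}, \eqref{upper}, \eqref{moments}, and scaling that
\[
r^\sigma L\varphi(x)/\varphi(x)\ge I(T)-\Lambda T-2\Lambda-e^T\Lambda Tr/\eta\ge1 .
\]
Thus $M^-\varphi\ge\varphi$ outside $B_\eta(x_1)$.

Set $c_\eta=\min\{e^{-3p}/2,\ e^{-2p}-e^{-3p}\}$. If $z-\varphi+e^{-3p}$ were negative somewhere, it would attain its minimum at a point $x$ with $\eta\le|x-x_1|<3$. There we would have $e^{-3p}\le M^-\varphi(x)\le c_\eta$, which is false. Hence $z\ge\varphi-e^{-3p}$. This gives $z(0)\ge c_\eta$ when $|x_1|\ge\eta$, and otherwise $z(0)\ge1$.
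\end{proof}

Let $Q_j$, $j\in\bZ$, be the usual smooth Fourier cutoffs, whose symbols equal $1$ on $B_{2^j}$ and vanish outside $B_{2^{j+1}}$. Let $P_j=Q_j-Q_{j-1}$. For $u\in C_b$ and $m\ge1$ we have the standard inequalities
\begin{equation}\label{LP}
\|D^mP_ju\|\le N2^{jm}\|P_ju\|,\qquad\|P_ju\|\le N\sup_{|h|=2^{-j}}\|(T_h-1)^mu\|,
\end{equation}
with $N=N(d,m)$. For the second one, split the symbol of $P_j$ smoothly into $d$ pieces supported where $|\xi_i|\ge|\xi|/(2\sqrt d)$, and divide the $i$th piece by $(\exp(\sqrt{-1}\,2^{-j}\xi_i)-1)^m$.

\begin{lemma}\label{poly}
Let $m\in\{2,3\}$, $0<\gamma<1$, and $m-1<\beta<m$. Suppose that $u\in C_b$ satisfies $\|(T_h-1)^mu\|\le\max\{|h|^\gamma,|h|^\beta\}$ for all $h$. Then there is a polynomial $q$ of degree less than $m$ such that $v=u-q$ satisfies $v(0)=0$ and
\[
|v(x+h)-v(x)|\le N|h|^\gamma+N|h|(|x|+|h|)^{\beta-1},\qquad N=N(d,\gamma,\beta).
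\]
\end{lemma}

\begin{proof}
By \eqref{LP}, the increments of $u-Q_0u=\sum_{j\ge1}P_ju$ are bounded by
\[
N\sum_{j\ge1}2^{-j\gamma}\min\{1,2^j|h|\}\le N|h|^\gamma .
\]
Those of $D^{m-1}Q_0u=\sum_{j\le0}D^{m-1}P_ju$ are bounded by
\[
N\sum_{j\le0}2^{j(m-1-\beta)}\min\{1,2^j|h|\}\le N|h|^{\beta-m+1}.
\]
Take for $q$ the Taylor polynomial of $Q_0u$ of degree $m-1$ at the origin, plus a constant.
\end{proof}

\section{Proofs of Theorems \ref{thm1} and \ref{thm3}}\label{sec3}

For $0<\gamma\le\beta$, let $\Psi(\gamma,\beta)$ be the set of positive functions $\psi$ on $(0,\infty)$ such that $\psi(r)r^{-\gamma}$ is nondecreasing and $\psi(r)r^{-\beta}$ is nonincreasing. Such functions are continuous, and we set $\psi(0)=0$. If $\omega_\beta$ is finite at one positive $r$, then it is finite everywhere, and $r^\sigma\omega_\beta(r)\in\Psi(\sigma,\beta)$ unless $\omega\equiv0$.

We begin with a H\"older estimate by doubling of variables, in the spirit of Ishii and Lions \cite{IL}. The non-local version of that method \cite{BCI} needs jumps nearly parallel to the segment joining the two points. Lemma \ref{hopf} lets us do without them.

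\begin{proposition}\label{holder}
Let $u\in C_b$.

i) Let $0<\gamma<1$, $\gamma\le\sigma$, and $A\ge0$. If $M^+(T_hu-u)\ge-A$ in $B_1(x_0)$ for all $|h|\le1$, then $u(x_0+h)-u(x_0)\le N(A+\|u\|)|h|^\gamma$ for all $h$.

ii) Let $\sigma\le\beta<1$. If $M^+(T_hu-u)\ge-2\omega(|h|)$ in $\bR^d$ for all $h$, then $\|T_hu-u\|\le N|h|^\sigma\omega_\beta(|h|)$.
\end{proposition}

\begin{proof}
Let $0<\gamma\le\beta<1$, $\psi\in\Psi(\gamma,\beta)$, and $R>0$. Suppose that
\begin{equation}\label{contra}
u(x_0+h_0)-u(x_0)>\psi(|h_0|)\quad\text{for some }h_0 .
\end{equation}
Then the function
\[
\Phi(x,h)=u(x+h)-u(x)-\psi(|h|)-2\|u\|\,\Theta((x-x_0)/R)
\]
attains a positive maximum at some $(\bar x,h)$ with $\bar x\in B_R(x_0)$, $h\ne0$, and $\psi(|h|)\le2\|u\|$. The function $z=\Phi(\bar x,h)-\Phi(\cdot,h)$ is nonnegative and vanishes at $\bar x$. Exchanging the endpoints of two increments gives
\begin{multline*}
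\Phi(\bar x,h)+\Phi(\bar x+y,h)=\Phi(\bar x,h+y)+\Phi(\bar x+y,h-y)\\+\psi(|h+y|)+\psi(|h-y|)-2\psi(|h|).
\end{multline*}
Fix $\eta$ so small that $c_0=2-(2+\eta)^\beta-\eta^\gamma>0$. By maximality,
\[
z(\bar x+y)\ge2\psi(|h|)-\psi(|h+y|)-\psi(|h-y|)\ge c_0\psi(|h|)\quad\text{for }|y-h|\le\eta|h| .
\]
Suppose now that $M^+(T_hu-u)\ge-A$ in $B_{5|h|}(\bar x)$. Then $M^-z\le A+N\|u\|R^{-\sigma}$ there. Since $z(\bar x)=0$, Lemma \ref{hopf}, applied to $z(\bar x+|h|\,\cdot)/(c_0\psi(|h|))$, shows that
\begin{equation}\label{twopoint}
\psi(|h|)\le N\big(A+\|u\|R^{-\sigma}\big)|h|^\sigma .
\end{equation}

For i), take $R=1/2$ and $\psi(r)=Cr^\gamma$ with $C>20\|u\|$. Then $|h|\le1/10$, so \eqref{twopoint} applies and gives $C\le N(A+\|u\|)$. Hence \eqref{contra} fails for larger $C$.

For ii), we may assume that $\omega_\beta$ is finite. Take $\psi(r)=Cr^\sigma(\omega_\beta(r)+\delta)$ with $\delta>0$, and $R$ so large that $\|u\|R^{-\sigma}\le\delta$. Then \eqref{twopoint} with $A=2\omega(|h|)$ gives $C\le N$. So \eqref{contra} fails for a fixed larger $C$ and all $x_0$. Let $\delta\to0$.
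\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Assertion i) follows from \eqref{structure} and Proposition \ref{holder} ii), with $\beta=\sigma+\alpha$ and $\omega(r)=r^\alpha\sup[f_{aa'}]_{C^\alpha}$. Assertion ii) follows from Lemma \ref{differences} and Proposition \ref{holder} i), applied at each $x_0\in B_1$.
\end{proof}

The next proposition is where concavity of the equation enters. It says that the positive second differences are negligible in comparison with the negative ones.

\begin{proposition}\label{concave}
Let $0<\gamma<1<\beta<2$ and $\psi\in\Psi(\gamma,\beta)$. Let $u\in C_b$ satisfy $M^+\delta_h^2u\ge-4\psi(|h|)|h|^{-\sigma}$ in $\bR^d$ for all $h\ne0$. Put
\[
S=\sup_{x,\,h\ne0}\frac{|\delta_h^2u(x)|}{\psi(|h|)},\qquad S_+=\sup_{x,\,h\ne0}\frac{\delta_h^2u(x)}{\psi(|h|)},
\]
and assume that $S<\infty$. Then for each $\theta\in(0,1)$,
\[
S_+\le\theta S+N(d,\sigma,\nu,\Lambda,\gamma,\beta,\theta).
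\]
\end{proposition}

\begin{proof}
We may assume $S_+>\theta S$. Fix $x$ and $h\ne0$. Replace $u$ by $u(x+|h|\,\cdot)/\psi(|h|)$ and $\psi$ by $\psi(|h|\,\cdot)/\psi(|h|)$. This preserves the hypotheses as well as $S$ and $S_+$, so we may take $x=0$, $|h|=1$, and $\psi(1)=1$.

The function $z=S_+-\delta_h^2u$ is nonnegative and satisfies $M^-z\le4$. By \eqref{identity},
\[
z(h)+2z(0)+z(-h)=4S_+-\delta_{2h}^2u(0)\ge(4-2^\beta)S_+=:8c_0S_+ .
\]
So $z(x_1)\ge2c_0S_+$ for some $x_1\in\{0,\pm h\}$. By Lemma \ref{poly},
\[
|z(y)-z(x_1)|\le NS|y-x_1|^\gamma\le N\theta^{-1}S_+|y-x_1|^\gamma\quad\text{for }y\in B_1(x_1).
\]
Hence $z\ge c_0S_+$ in $B_\eta(x_1)$ for some $\eta=\eta(d,\gamma,\beta,\theta)$. If $c_0c_\eta S_+\ge4$, Lemma \ref{hopf} gives $z(0)\ge c_0c_\eta S_+$. In the original variables, this says
\[
\delta_h^2u(x)\le(1-c_0c_\eta)S_+\psi(|h|).
\]
As $x$ and $h$ were arbitrary, this contradicts the definition of $S_+$. Therefore $S_+<4/(c_0c_\eta)$.
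\end{proof}

\begin{proposition}[Liouville theorem]\label{liouville}
Let $\beta_0=\max\{1,\sigma\}$. Let $V\ge0$ be convex, with $V(0)=0$ and $V(x)\le|x|^{\beta_0}$ for $|x|\ge1$. Suppose that for all $h$,
\[
M^+(T_hV-V)\ge0,\qquad M^-\delta_h^2V\le0\qquad\text{in }\bR^d .
\]
Then $V\equiv0$.
\end{proposition}

\begin{proof}
Put $g(r)=\max_{|x|\le r}V$. By convexity, the Lipschitz constant of $V$ on $B_r$ is at most $g(2r)/r$. In particular $T_hV-V$ is admissible, since $\beta_0-1<\sigma$. Suppose that $V\not\equiv0$.

\emph{Case 1: $\sigma\le1$.} The ratio $g(r)/r$ increases to a limit $p\in(0,1]$, and by convexity $V$ is $p$-Lipschitz. Given $r$, choose a unit vector $e$ with $V(re)=g(r)$, and put
\[
z(x)=1-\frac{V(r(x+e))-V(rx)}{pr}.
\]
Then $z\ge0$, $M^-z\le0$, and $z(x)\ge1-|x+e|\ge1/2$ in $B_{1/2}(-e)$. Lemma \ref{hopf} gives $1-g(r)/(pr)=z(0)\ge c_{1/2}/2$. This is false for large $r$.

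\emph{Case 2: $\sigma>1$.} For $R\ge1$ put $A(R)=\sup_{r\ge R}g(r)r^{-\sigma}\in(0,1]$. We first show that
\begin{equation}\label{above}
\inf_{L\in\cL_\sigma}\int\zeta V\,d\mu\le NA(R)
\end{equation}
for every continuous $\zeta$ with $0\le\zeta\le1$ and compact support in $B_R\setminus\{0\}$.

Write $A=A(R)$. The function $V(x)-2AR^{\sigma-2}|x|^2$ vanishes at $0$ and is negative for $|x|\ge R$. So it attains its maximum at some $x_0\in B_R$. With $p=4AR^{\sigma-2}x_0$, the function $w=T_{x_0}V-V$ therefore satisfies
\[
w(y)\le w(0)+p\cdot y+2AR^{\sigma-2}|y|^2-V(y).
\]
For $|y|\ge R$, the Lipschitz bound on $B_{2|y|}$ gives $w(y)\le8AR|y|^{\sigma-1}\le8AR^{\sigma-1}|y|$. Also $w(0)\ge0$ and $|p|\le4AR^{\sigma-1}$. It follows that
\[
\varphi(y)=w(0)+p\cdot y+12A\min\{R^{\sigma-2}|y|^2,R^{\sigma-1}|y|\}-\zeta(y)V(y)
\]
touches $w$ from above at $0$. By Lemma \ref{pointwise}, $M^+\varphi(0)\ge0$. Together with \eqref{moments} this gives \eqref{above}.

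Next we show that for each $\theta>0$ there is $c(\theta)>0$ such that
\begin{equation}\label{below}
\int_{r\le|y|\le\kappa r}V\,d\mu\ge c(\theta)\quad\text{if }L\in\cL_\sigma,\ r\ge1,\text{ and }g(r)\ge\theta r^\sigma .
\end{equation}
Here $\kappa=(4\Lambda/\nu)^{1/(2-\sigma)}$, which exceeds $1$ by \eqref{lower} and \eqref{moments}. Choose a unit vector $e$ with $V(re)=g(r)$. A subgradient of $V$ at $re$ is a nonnegative multiple of $e$, because $re$ maximizes $V$ on $\overline B_r$. Hence $V(y)\ge g(r)$ when $e\cdot y\ge r$. Let $E=\{y\in B_{\kappa r}:|e\cdot y|>r\}$. By \eqref{lower} and \eqref{moments},
\[
\nu(\kappa r)^{2-\sigma}\le2\Lambda r^{2-\sigma}+(\kappa r)^2\mu(E),\quad\text{so that}\quad\mu(E)\ge\tfrac\nu2(\kappa r)^{-\sigma}.
\]
Fix $y\in E$, and put $h=y/2$ and $z=\delta_h^2V\ge0$. By \eqref{identity},
\[
z(h)+2z(0)+z(-h)=V(y)+V(-y)\ge\theta r^\sigma .
\]
So $z(x_1)\ge\theta r^\sigma/4$ for some $x_1\in\{0,\pm h\}$. The Lipschitz constant of $z$ on $B_{2\kappa r}$ is at most $Nr^{\sigma-1}$. Hence $z\ge\theta r^\sigma/8$ in $B_{\eta\kappa r}(x_1)$, where $\eta\in(0,1)$ depends on $\theta$ but not on $r$ or $y$. Applying Lemma \ref{hopf} to $8z(h+\kappa r\,\cdot)/(\theta r^\sigma)$, we get
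\[
V(y)\ge V(y)-2V(h)=z(h)\ge c_\eta\theta r^\sigma/8 .
\]
Integration over $E$ proves \eqref{below}.

If $\limsup_{r\to\infty}g(r)r^{-\sigma}>0$, then \eqref{below} holds with one $\theta$ on infinitely many disjoint annuli. This contradicts \eqref{above}, since $A(R)\le1$. Therefore $A(R)\to0$ as $R\to\infty$. But $V\not\equiv0$, so \eqref{below} applies to at least one pair $r,\theta$. Then \eqref{above} gives $c(\theta)\le NA(R)$ for all large $R$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
The first inequality in \eqref{main} is part of \eqref{structure}. By \eqref{structure} and Proposition \ref{holder} i), every solution belongs to $C^\gamma(\bR^d)$ with $\gamma=\min\{1,\sigma\}/2$.

\emph{Step 1: fixed $\sigma$.} We prove the second inequality with $\delta_h^2$ in place of $(T_h-1)^3$, which is stronger. Let $\beta_0=\max\{1,\sigma\}$, and fix $\beta_*\in(\beta_0,\min\{2,1+\sigma\})$. If the assertion is false, there are exponents $\beta_k\in(\beta_0,\beta_*)$ tending to $\beta_0$, and solutions $u_k$ of equations with moduli $\omega^k$, for which the inequality fails with $\beta=\beta_k$ and $N=k$. Put
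\[
\psi_k(r)=r^\sigma\omega^k_{\beta_k}(r)+\epsilon_kr^\gamma\in\Psi(\gamma,\beta_k),\qquad S_k=\sup_{h\ne0}\frac{\|\delta_h^2u_k\|}{\psi_k(|h|)},
\]
where $\epsilon_k>0$ is so small that $S_k>k$. Since $u_k\in C^\gamma$, $S_k$ is finite. By \eqref{structure}, Proposition \ref{concave} applies to $u_k$ and $\psi_k$ with the exponents $\gamma,\beta_*$. Hence the corresponding one-sided suprema satisfy
\begin{equation}\label{small}
\limsup_{k\to\infty}S_{k,+}/S_k\le0 .
\end{equation}

Choose $x_k$, $r_k>0$, and unit vectors $e_k$ with $|\delta^2_{r_ke_k}u_k(x_k)|\ge S_k\psi_k(r_k)/2$. Put
\[
v_k(x)=\frac{u_k(x_k+r_kx)}{S_k\psi_k(r_k)}-q_k(x),
\]
where $q_k$ is the affine function given by Lemma \ref{poly} with the exponents $\gamma,\beta_*$. Then
\[
\|\delta_h^2v_k\|\le\max\{|h|^\gamma,|h|^{\beta_k}\},\qquad|\delta^2_{e_k}v_k(0)|\ge1/2 .
\]
Since $\beta_k-\sigma<1$, we have $r_k^\sigma\omega^k(r_kt)\le\max\{1,t\}\psi_k(r_k)$. So for finitely supported $\rho$, \eqref{structure} gives
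\begin{equation}\label{rescaled}
M^+\big((v_k)_\rho-v_k\big)\ge-\frac2{S_k}\int\max\{1,|h|\}\,\rho(dh).
\end{equation}
By Lemma \ref{poly}, a subsequence of $v_k$ converges locally uniformly to a function $v$, and $|(v_k)_\rho-v_k|\le C_\rho(1+|x|)^{\beta_*-1}$. As $\beta_*-1<\sigma$, Lemma \ref{stability} gives $M^+(v_\rho-v)\ge0$. In particular, for all $h$,
\[
M^+\delta_h^2v\ge0,\qquad M^+(v-T_hv)\ge0,
\]
the latter because $v-T_hv$ is a translate of $T_{-h}v-v$.

The function $v$ is not affine, and by \eqref{small} it is concave. Let $l$ be an affine function touching $v$ from above at $0$, and put $V=l-v$. For $|x|\ge1$,
\[
0\le V(x)\le\delta_x^2V(0)\le|x|^{\beta_0}.
\]
Proposition \ref{liouville} gives $V\equiv0$, a contradiction.

\emph{Step 2: uniformity as $\sigma\to2$.} Let $\cP^+(X)$ and $\cP^-(X)$ be the maximum and the minimum of $\operatorname{tr}(AX)$ over $\nu I\le A\le2\Lambda I$. We use the Evans--Krylov theorem in the following form \cite[Theorem 6.6]{CC}. There are $\alpha_0\in(0,1)$ and $N_0$, depending only on $d,\nu,\Lambda$, with this property: if $F$ is concave, $\cP^-(Y)\le F(X+Y)-F(X)\le\cP^+(Y)$ for all symmetric $X,Y$, and $v$ is a viscosity solution of $F(D^2v)=0$ in $B_1$, then $v\in C^{2,\alpha_0}(B_{1/2})$ and
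\begin{equation}\label{EK}
[D^2v]_{C^{\alpha_0}(B_{1/2})}\le N_0\big(\|v\|_{L_\infty(B_1)}+|F(0)|\big).
\end{equation}

Take $\varepsilon=\alpha_0/4$. If the last assertion of the theorem is false, there are $\sigma_k\to2$ and solutions $u_k$ for which \eqref{main} fails with $\beta_k=\sigma_k+\varepsilon$ and $N=k$. Define $\psi_k$, $S_k$, and $v_k$ as in Step 1, but with third differences, and with the quadratic polynomials $q_k$ given by Lemma \ref{poly} for $m=3$, $\gamma=1/2$, and $\beta=2+\varepsilon$. Inequality \eqref{rescaled} still holds, because $(q_k)_\rho-q_k$ is affine and $\sigma_k>1$. A subsequence of $v_k$ converges locally uniformly to a function $v$. It satisfies $|v|\le N(1+|x|)^{2+\varepsilon}$ and is not a polynomial of degree at most two. Moreover, $|(v_k)_\rho-v_k|\le C_\rho(1+|x|)^{1+\varepsilon}$.

Let $\varphi\in C^2$ be $O((1+|x|)^{1+\varepsilon})$. The factor $2-\sigma_k$ in \eqref{moments} makes the jumps outside any fixed ball negligible. So for each $x$, uniformly in $L\in\cL_{\sigma_k}$,
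\[
L\varphi(x)=\tfrac12\operatorname{tr}\big(A_LD^2\varphi(x)\big)+o(1),\qquad\nu I\le A_L:=\int_{B_1}y\otimes y\,d\mu\le2\Lambda I .
\]
A local test function for $v_\rho-v$ can be modified away from the contact point to become a global one with this growth. Thus Lemma \ref{stability} gives
\begin{equation}\label{pucci}
\cP^+\big(D^2(v_\rho-v)\big)\ge0\quad\text{in }\bR^d
\end{equation}
in the viscosity sense. By approximation, \eqref{pucci} extends to the set $\mathcal R$ of probability measures with $C_0^\infty$ densities. This set is convex and translation invariant. Define
\[
F(X)=\sup_{\rho\in\mathcal R}\cP^-\big(X-D^2v_\rho(0)\big)=\sup_{\rho\in\mathcal R}\cP^-\big(X-D^2v_\rho(x)\big),
\]
where $x$ is any point. If a $C^2$ function $\varphi$ touches $v$ locally from below at $x$, then $v_\rho-\varphi$ touches $v_\rho-v$ locally from above at $x$. So \eqref{pucci} gives $F(D^2\varphi(x))\le0$. Such contact points exist, so $F$ is finite. It is concave and satisfies the ellipticity condition above. Clearly $F(D^2v_\rho)\ge0$, and letting $\rho$ concentrate at $0$ shows that $v$ is a subsolution. Hence $F(D^2v)=0$ in $\bR^d$. Applying \eqref{EK} to $R^{-2}v(R\,\cdot)$, we get
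\[
[D^2v]_{C^{\alpha_0}(B_{R/2})}\le NR^{-\alpha_0}\big(R^\varepsilon+|F(0)|\big)\to0\quad\text{as }R\to\infty .
\]
So $v$ is a polynomial of degree at most two, a contradiction.
\end{proof}

\section{Classical solvability and local estimates}\label{sec4}

\begin{proof}[Proof of Theorem \ref{thm2}]
Inequality \eqref{Lbound} also holds for $(-\Delta)^{\sigma/2}$, with a constant that stays bounded as $\sigma\to2$. By \eqref{main}, \eqref{LP}, and \eqref{Lbound},
\[
\|LP_ju\|+2^{-j}\|DLP_ju\|\le N\omega_\beta(2^{-j}).
\]
Also $\|LQ_ju\|\le N2^{j\sigma}\|u\|$, which tends to zero as $j\to-\infty$. Suppose that
\[
\Sigma(r):=\int_0^\infty\min\{1,r/s\}\,\omega_\beta(s)\,\frac{ds}s<\infty .
\]
Then $LQ_ju\to Lu$ as $j\to\infty$, uniformly in $x$ and $L$. Thus $Lu$ is bounded, and with $r=|x-y|$,
\[
|Lu(x)-Lu(y)|\le N\sum_{j\in\bZ}\min\{1,2^jr\}\,\omega_\beta(2^{-j})\le N\Sigma(r).
\]
In case i) we take $\omega(r)=r^\alpha\sup_a[f_a]_{C^\alpha}$. Then $\omega_\beta=\omega$ and $\Sigma\le N\omega$, so \eqref{schauder} follows from this and \eqref{main}. In case ii), the monotonicity of $\omega$ gives
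\[
\omega_\beta(s)\le s^{\bar\alpha}\int_s^\infty\omega(t)t^{-1-\bar\alpha}\,dt .
\]
By Fubini's theorem, $\Sigma(r)\le N\int_0^\infty\min\{t,r\}^{\bar\alpha}\omega(t)t^{-1-\bar\alpha}dt$, which is \eqref{dini}.

In both cases $G=\inf_a(L_au-f_a)-\lambda u$ is continuous. Fix $x_0$ and $\delta>0$. Since $Q_ju\to u$ uniformly, the function $u-Q_ju-\delta\Theta(\cdot-x_0)$ has for large $j$ a global maximum at a point $x_j$, and $x_j\to x_0$. Testing the equation at $x_j$ and letting $j\to\infty$ gives $G(x_0)\ge-N\delta$. Likewise $G(x_0)\le N\delta$. So $G\equiv0$.

We turn to iii). Uniqueness follows from Lemma \ref{differences} with $\rho$ the point mass at $0$. For existence we use a monotone approximation, as in \cite{BS}. Each $L_a$ generates a semigroup $e^{tL_a}$ of convolutions with probability measures. For $t>0$, the map
\[
u\mapsto(1+\lambda t)^{-1}\inf_a\big(e^{tL_a}u-tf_a\big)
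\]
is a contraction of the closed set
\[
\{u\in C_b:\ \lambda\|u\|\le\sup_a\|f_a\|,\ \lambda\|T_hu-u\|\le\omega(|h|)\text{ for all }h\}
\]
into itself. Its fixed point $u_t$ satisfies $\inf_a\big(t^{-1}(e^{tL_a}-1)u_t-f_a\big)=\lambda u_t$. Along a sequence $t\to0$, $u_t$ converges locally uniformly to some $u$ in this set.

Let $\varphi\in C_b^\infty$ touch $u$ from above at $x_0$, and define $\tilde\varphi$ as in the proof of Lemma \ref{stability}, with $\tau=0$. Then $u_t-\tilde\varphi$ has a global maximum at points $x_t\to x_0$. At $x_t$,
\[
t^{-1}(e^{tL_a}-1)u_t\le t^{-1}(e^{tL_a}-1)\tilde\varphi\le L_a\tilde\varphi+t\|L_a^2\tilde\varphi\| .
\]
The last norm is bounded uniformly in $a$ by \eqref{Lbound}. Letting $t\to0$, and then $\delta\to0$ and $R\to\infty$, we see that $u$ is a subsolution. In the same way it is a supersolution.
\end{proof}

\begin{remark}\label{linear}
Let $u\in C_b$ satisfy a single linear equation $Lu-\lambda u=f$ in the sense of distributions, with $f$ bounded. Then $P_ju$ is a smooth solution with right-hand side $P_jf$. We apply Theorem \ref{thm1} to it with $\omega\equiv2\|P_jf\|$. By \eqref{LP} and $P_j=\sum_{|i-j|\le1}P_iP_j$, this gives
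\[
\|P_ju\|\le N2^{-j\sigma}\|P_jf\|,\qquad j\in\bZ .
\]
Summing as above, we obtain \eqref{schauder} for all $\alpha\in(0,1)$, as well as the log-Lipschitz estimate of \cite[Theorem 1.2]{DK} for Lipschitz $f$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{local}]
We adapt the cutoff argument of \cite[Section 5]{DK} to viscosity solutions. Let $A=\sup_a\|f_a\|_{C^\alpha(B_3)}+\|u\|_{C^\alpha(\bR^d)}$. Take $\gamma=\alpha$ if $\sigma<1$, and $\gamma\in(\sigma+\alpha-1,1)$ if $\sigma\ge1$. Then $\gamma\ge\alpha$, $1+\gamma-\alpha>\sigma$, and $[u]_{C^\gamma(B_2)}\le NA$. For $\sigma\ge1$ the last bound follows from Theorem \ref{thm3} ii) by scaling and covering. Put
\[
\Gamma_a(w)=\int(T_y\chi-\chi)(T_yw-w)\,\mu_a(dy),\qquad H_a=uL_a\chi+\Gamma_a(u).
\]
For $|y|\le1/4$, the function $T_y\chi-\chi$ is supported in $B_{7/4}$ and has $C^1$ norm at most $N|y|$, while $\|T_yu-u\|_{C^\alpha(B_{7/4})}\le NA|y|^{\gamma-\alpha}$. For $|y|>1/4$ we use the norm of $u$ in $C^\alpha(\bR^d)$. Hence
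\[
\|(T_y\chi-\chi)(T_yu-u)\|_{C^\alpha(\bR^d)}\le NA\min\{1,|y|\}^{1+\gamma-\alpha},
\]
and \eqref{moments} gives $\|H_a\|_{C^\alpha(\bR^d)}\le NA$. By Theorem \ref{thm2} i), it remains to check that $\chi u$ is a solution of
\[
\inf_a\big(L_a(\chi u)-\chi f_a-H_a\big)=0\quad\text{in }\bR^d .
\]

Let $\varphi\in C_b^\infty$ touch $\chi u$ from above at $x$. If $\chi(x)=0$, then $(\chi u)(x+y)=O(|y|^2)$. So $\nabla\varphi(x)=0$ and, for all $a$,
\[
L_a\varphi(x)\ge\int(\chi u)(x+y)\,\mu_a(dy)=H_a(x).
\]
If $\chi(x)>0$, put for small $r$
\[
\varphi_r=u+\big(1-\zeta_r(\cdot-x)\big)(\varphi-\chi u)/\chi .
\]
This function is smooth near $x$ and touches $u$ from above at $x$. Also $\chi\varphi_r\le\varphi$, with equality near $x$. Therefore
\[
L_a\varphi(x)\ge L_a(\chi\varphi_r)(x)=\chi(x)L_a\varphi_r(x)+H_a(x)+\Gamma_a(\varphi_r-u)(x).
\]
The last term is $O\big(\int_{B_{2r}}|y|^{1+\gamma}d\mu_a\big)$, which tends to zero with $r$ uniformly in $a$. By Lemma \ref{pointwise}, $\inf_a(L_a\varphi_r-f_a)(x)\ge0$. So $\chi u$ is a subsolution. Reversing the inequalities shows that it is a supersolution.
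\end{proof}

\section{Optimality of the exponents}\label{sec5}

We first prove Theorem \ref{thm4} for $d=1$. Let $1<\beta<2$, $\ell=e^{2\pi}$, and
\[
v_0(x)=|x|^\beta,\qquad v_1(x)=\sgn(x)|x|^\beta\cos\log|x| .
\]
Then $v_i(\ell x)=\ell^\beta v_i(x)$. Let $L_0$ be the symmetric operator with kernel $|y|^{-1-\sigma}$. By a \emph{bump} we mean an even probability density $\rho\in C_0^\infty(\bR\setminus\{0\})$, and we write $J_\rho w=w_\rho-w$. The functions $J_\rho v_i$ are $C^1$, and they tend to zero at infinity because $\beta<2$.

For $j\in\bZ$, the \emph{rescaling} of $L=L_0+AJ_\rho$ is
\[
L^{(j)}=L_0+A\ell^{-j\sigma}J_{\rho^{(j)}},\qquad\rho^{(j)}=\ell^{-j}\rho(\ell^{-j}\cdot).
\]
If $A\ge0$ is fixed and $\rho$ ranges over the convex hull of finitely many bumps, then all the rescalings together form a regular family.

The derivative $v_1'(y)=|y|^{\beta-1}(\beta\cos\log|y|-\sin\log|y|)$ is even. It takes arbitrarily large values of either sign on arbitrarily long intervals. So for each $T>0$ there are bumps $\rho_\pm$, supported outside $[-2,2]$, such that
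\begin{equation}\label{bumps}
\pm(J_{\rho_\pm}v_1)'\ge1\quad\text{on }[-T,T].
\end{equation}
In this section $N$ may depend on objects that have already been fixed.

\begin{proof}[Proof of Theorem \ref{thm4} i)]
\emph{Step 1.} We construct a convex function $v$ and a regular family $\{L_z\}_{z\in\bR}$ such that
\begin{equation}\label{maxat}
L_z(T_xv-T_zv)(0)\le0\quad\text{for all }x,z\in\bR .
\end{equation}
Since $\sigma<\beta<1+\sigma$, we may define $Ew(x)=L_0(T_xw-w)(0)$ for $w=v_0,v_1$. For $x,y\ne0$,
\[
\tfrac12\big(|x+y|^\beta+|x-y|^\beta\big)\le(x^2+y^2)^{\beta/2}<|x|^\beta+|y|^\beta,
\]
that is, $\delta_y^2v_0(x)<\delta_y^2v_0(0)$. Hence $J_\rho v_0$ has a strict positive maximum at $0$ for every bump $\rho$. By homogeneity,
\[
Ev_0=-c|x|^{\beta-\sigma}\ \text{ with }c>0,\qquad Ev_1=\sgn(x)\operatorname{Re}\big(c'|x|^{\beta-\sigma+i}\big)\ \text{ with }c'\in\mathbb C .
\]

Take $\rho_\pm$ as in \eqref{bumps} with $T=1$. For small $\kappa>0$ and $t\in[0,1]$ put
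\[
v=v_0+\kappa v_1,\qquad\rho_t=t\rho_++(1-t)\rho_-,\qquad D_t=J_{\rho_t}v .
\]
For small $\kappa$ we have $Ev\le0$ and $v''\ge\frac12\beta(\beta-1)|x|^{\beta-2}$. The first inequality is \eqref{maxat} for $z=0$. The second shows that $v$ is convex, and gives $r_0\in(0,1)$, independent of $t$ and of small $\kappa$, such that
\[
D_t''\le-1\quad\text{for }0<|x|\le r_0 .
\]
The functions $J_{\rho_\pm}v_1$ are bounded. So we can fix $\kappa$ small enough, and $c_1>0$, such that
\[
D_t(x)\le D_t(0)-2c_1\quad\text{for }|x|\ge r_0,\ t\in[0,1].
\]
Since $J_\rho v_0$ is even, $D_1'(0)\ge\kappa$ and $D_0'(0)\le-\kappa$. Choose $r_1\in(0,r_0/2)$ such that for $|z|\le r_1$ and all $t$,
\[
D_1'(z)\ge\kappa/2,\qquad D_0'(z)\le-\kappa/2,\qquad D_t(z)\ge D_t(0)-c_1 .
\]

Let $r_1/\ell\le|z|\le r_1$, and let $A$ be large, independently of $z$. Then there is $t=t(z)\in[0,1]$ for which $W=Ev+AD_t$ satisfies $W'(z)=0$. We claim that $W\le W(z)$ on $\bR$. For $|x-z|\le|z|/2$ this holds because $W''\le N-A<0$ there. For other $x$ we use $Ev(x)-Ev(z)\le N$ and $A|D_t'(z)|=|(Ev)'(z)|\le N$. They give
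\[
W(x)-W(z)\le\begin{cases}N-Az^2/8&\text{if }|x|\le r_0,\ |x-z|>|z|/2,\\ N-Ac_1&\text{if }|x|\ge r_0 .\end{cases}
\]
Both bounds are negative for large $A$. So \eqref{maxat} holds for these $z$ with $L_z=L_0+AJ_{\rho_{t(z)}}$. Taking $L_{\ell^jz}=L_z^{(j)}$, we obtain it for all $z\ne0$.

\emph{Step 2.} Let $q_1,\dots,q_5$ be the polynomials $1,-1,x,-x,x^2$. Take a compactly supported function $u$, smooth away from $0$, such that
\[
u(x)=-v(x),\qquad u(x\pm10i)=q_i(x)\qquad\text{for }|x|\le2,\ i=1,\dots,5 .
\]
Let $J_i=J_\rho$ for a bump $\rho$ supported in $\{||y|-10i|<1\}$. On $[-1,1]$ we have $J_iu=q_i+v$, up to an additive constant when $i=5$. All these functions are convex. For $|x|,|z|\le1$, write
\[
L_zu(x)=G_z(x)-L_z(T_xv-T_zv)(0),
\]
where
\[
G_z(x)=L_zu(z)+L_z\big((T_x-T_z)(u+v)\big)(0).
\]
The functions $G_z$ are bounded in $C^2([-1,1])$ uniformly in $z$. Indeed, $u\in C^\beta$ with $\beta>\sigma$, while $u+v$ vanishes on $[-2,2]$ and its first two derivatives are $O(|y|^{\beta-1})$, with $\beta-1<\sigma$.

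Fix $A_5>0$ such that all the functions $G_z+A_5J_5u$ are convex on $[-1,1]$. For $|z|\le r_2$, with $r_2$ small, the four vectors $(J_iu(z),(J_iu)'(z))$, $i\le4$, are close to $(\pm1,0)$ and $(0,\pm1)$. So there are $A_1(z),\dots,A_4(z)\ge0$, bounded uniformly in $z$, such that $G_z+\sum_{i=1}^5A_iJ_iu$ vanishes at $z$ together with its derivative. Being convex, this function is nonnegative on $[-1,1]$. By \eqref{maxat}, the regular family $\tilde L_z=L_z+\sum_{i=1}^5A_iJ_i$, $|z|\le r_2$, satisfies
\[
\tilde L_zu\ge0\ \text{ on }[-1,1],\qquad\tilde L_zu(z)=0 .
\]
Thus $f=\inf_{|z|\le r_2}\tilde L_zu$ vanishes on $[-r_2,r_2]$. It is bounded and Lipschitz, because the functions $\tilde L_zu$ and $\tilde L_zu'$ are uniformly bounded on $\{|x|\ge r_2/2\}$. The equation $\inf_z\tilde L_zu=f$ holds pointwise, with absolutely convergent integrals, and hence also in the viscosity sense. Finally, $u(0)=u'(0)=0$ and $|u(x)|\ge(1-\kappa)|x|^\beta$ near $0$. So $u$ is not $C^{\beta'}$ near $0$ for any $\beta'>\beta$.
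\end{proof}

\begin{proof}[Proof of Theorem \ref{thm4} ii)]
Now $\beta<\sigma$, so $L_0v_1(x)$ is defined for $x\ne0$. By homogeneity it has the form $\sgn(x)\operatorname{Re}(c'|x|^{\beta-\sigma+i})$. Let $1\le\min\{|x|,|z|\}\le\ell$. Then
\[
|L_0v_1(x)-L_0v_1(z)|\le N\min\{1,|x-z|\}.
\]
Take $\rho_\pm$ as in \eqref{bumps} with $T=\ell$. The functions $J_{\rho_\pm}v_1$ are odd. So at each point of $\{1\le|y|\le\ell\}$, one of them is at least $1$ and the other is at most $-1$. Choose $T'\ge\ell$ with $|J_{\rho_\pm}v_1|\le1/2$ outside $[-T',T']$, and take a second pair of bumps satisfying \eqref{bumps} with $T'$. For one of these four bumps,
\[
J_\rho v_1(x)-J_\rho v_1(z)\ge\min\{1/2,|x-z|\}.
\]
Indeed, use the second pair if $|x|,|z|\le T'$, and the first pair otherwise.

Let $\mathcal K$ consist of all rescalings of the four operators $L_0+AJ_\rho$, with $A$ large. By scaling, for all $x,z\ne0$ there is $L\in\mathcal K$ with $Lv_1(x)\ge Lv_1(z)$. Therefore
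\[
\inf_{z\ne0}\sup_{L\in\mathcal K}\big(Lv_1(x)-Lv_1(z)\big)=0\quad\text{for }x\ne0 .
\]
Put $u=(1-\zeta_2)v_1$. Let $G_L=L(u-v_1)$ on $[-1,1]$, extended continuously by constants to $\bR$. These functions are uniformly bounded and uniformly Lipschitz. The function
\[
g(x)=\inf_{z\ne0}\sup_{L\in\mathcal K}\big(Lu(x)-G_L(x)-Lv_1(z)\big),\qquad g(0)=0,
\]
vanishes on $[-1,1]$. It is bounded and Lipschitz, since the $Lu$ are uniformly so on $\{|x|\ge1/2\}$. With $f_{z,L}=Lv_1(z)+G_L+g$, the equation $\inf_z\sup_L(Lu-f_{z,L})=0$ holds classically for $x\ne0$. No smooth function touches $u$ at $0$ from either side, because $u'(0)=0$ and $u(x)/x^2$ is unbounded above and below. Hence $u$ is a solution in $\bR$. It is clearly not $C^{\beta'}$ near $0$ for any $\beta'>\beta$.
\end{proof}

For $d>1$, regard $u$ and the data as functions of $x_1$. Replace $|y_1|^{-1-\sigma}$ by a suitable multiple of $|y|^{-d-\sigma}$. Multiply each bump living at scale $s$ by $s^{1-d}\phi(y'/s)$, where $\phi\in C_0^\infty(\bR^{d-1})$ is an even probability density. The resulting family is regular and acts on functions of $x_1$ as before. This completes the proof of Theorem \ref{thm4}.

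\begin{remark}\label{onesided}
Let $d=1$, $\sigma<1$, and $L_\pm w(x)=\int_0^\infty(w(x\pm y)-w(x))y^{-1-\sigma}dy$. These operators satisfy \eqref{upper}, and they satisfy \eqref{lower} without the positive part. For $w=-|x|$ we have $L_\pm(T_xw-w)(0)\ge0$, with equality when $\pm x\ge0$. Put $u=(1-\zeta_2)w$. The functions $G_\pm(x)=L_\pm u(x)-L_\pm(T_xw-w)(0)$ are Lipschitz on $[-1,1]$; extend them continuously by constants. Then $g=\min_\pm(L_\pm u-G_\pm)$ vanishes on $[-1,1]$ and is bounded and Lipschitz. So $u$ solves \eqref{bellman} with $\lambda=0$ and bounded Lipschitz data $f_\pm=G_\pm+g$, but $u\notin C^1$. Thus Theorem \ref{thm1} fails for these operators.
\end{remark}

\end{document}
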